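\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\P{\mathbb P}\def\E{\mathbb E}\def\R{\mathbb R}\def\D{\mathbb D}
\def\HH{\mathbb H}\def\A{\mathbb A}\def\M{\mathcal M}\def\En{\mathcal E}
\def\CR{\operatorname{CR}}\def\SLE{\operatorname{SLE}}\def\diam{\operatorname{diam}}

\begin{document}
\title{Liouville first passage percolation at zero temperature:\\ the dimension of the continuum geodesic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
At zero temperature, a geodesic of Liouville first passage percolation becomes a watershed: it never returns to a component of a sublevel set of the field. We construct the watershed of the continuum Gaussian free field from this property and determine its Hausdorff dimension. The dimension equals $2-p_*^2/2$, where $p_*$ is the unique zero of the ground state energy of an explicit operator on $L^2(\R)$. Numerically, the dimension is $1.164$.
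\end{abstract}

\section{Introduction}

In Liouville first passage percolation, a vertex $v$ has weight $e^{\xi\phi(v)}$, where $\phi$ is a two-dimensional Gaussian free field (GFF) and $\xi$ is the inverse temperature. Ding and Zhang \cite{DZ} proved that geodesics have length exponent larger than $1$ when $\xi$ is small. To our knowledge, the value of this exponent, or of its continuum counterpart, is not known for any $\xi>0$. We compute the continuum value at $\xi=\infty$.

On a finite graph the geodesic stabilizes as $\xi\to\infty$. The limit is known as the watershed, or minimal spanning tree path. It never re-enters a \emph{lake}, that is, a component of a sublevel set, because one vertex above the lake costs more than the whole lake. Suppose that its endpoints divide the boundary into a red arc and a blue arc. A region enclosed between a lake and the red arc must then lie on the red side of the path. This rule turns out to determine the geodesic of the continuum field.

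Let $\Phi$ be a zero-boundary GFF in the unit disk $\D$, with height gap $2\lambda$. Let $\A_t$ be its first passage set at level $-2\lambda t$ \cite{ALS}. Informally, $\A_t$ consists of the points joined to $\partial\D$ by a path on which $\Phi\ge-2\lambda t$. The components of $\D\setminus\A_t$ are Jordan domains, the \emph{lakes of depth $t$}. If $O$ is a lake and a deeper lake $U\subseteq O$ touches $\partial O$, the components of $O\setminus\overline U$ are called \emph{pockets}. A pocket is bounded by a closed arc of $\partial O$, its \emph{base}, and an arc of $\partial U$, its \emph{shore}.

Fix a step $w=2^{-n}$, $n\ge1$. Given a lake $O$ of depth $t$ and a closed arc $R\subseteq\partial O$, consider the lakes of depth $t+w$ in $O$ and their pockets. Each such lake $U$ inherits the arc
\begin{equation}\label{rule}
R(U)=\begin{cases}\partial U,&\text{if $R=\partial O$ or $U$ lies in a pocket with base in $R$},\\
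\text{the arc of $\partial U$ spanned by $R\cap\partial U$},&\text{otherwise}.\end{cases}
\end{equation}
The spanned arc runs counterclockwise from the first point of $R\cap\partial U$ along $R$ to the last, and is empty if there are none. Start with the upper half circle red and the lower half circle blue, and iterate \eqref{rule} for each colour. Proposition~\ref{colour} shows that the arcs increase as $w\downarrow0$, and that in the limit they divide the boundary of every lake of dyadic depth. Such a lake is therefore \emph{red}, \emph{blue} or \emph{mixed}. The \emph{zero-temperature geodesic} from $-1$ to $1$ is the set
$$\Gamma=\D\cap\overline{\textstyle\bigcup\{\text{red lakes}\}}\cap\overline{\textstyle\bigcup\{\text{blue lakes}\}}.$$
It is a conformally invariant function of $\Phi$. For $p\in(1,2)$ define
$$\En(p)=\pi p\cot\frac{\pi p}2-2+\inf_\psi\left\{\iint\frac{\cosh\frac{p(\tau-\tau')}2}{4\sinh^2\frac{\tau-\tau'}2}\big(\psi(\tau)-\psi(\tau')\big)^2d\tau\, d\tau'+\int\tau\coth\frac\tau2\;\psi(\tau)^2d\tau\right\},$$
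where the infimum is over real $\psi\in C_c^\infty(\R)$ with $\int\psi^2=1$.

\begin{theorem}\label{dim}
The function $\En$ has a unique zero $p_*\in(1,2)$, and almost surely
$$\dim_H\Gamma=d_*:=2-\frac{p_*^2}2 .$$
Moreover, $1.15<d_*<1.25$.
\end{theorem}

We deduce Theorem~\ref{dim} from a sharp moment estimate. For $z\in\D$, let $O_t$ be the lake of depth $t$ containing $z$. Let $\theta_t$ be the harmonic measure of its red arc from $z$, and let $r_t=\CR(z,O_t)/\CR(z,\D)$, where $\CR$ is the conformal radius. The law of $(r_t,\theta_t)$ depends only on $\theta=\theta_0$. For Borel $f\ge0$ on $(0,1)$, extended by $f(0)=f(1)=0$, put
$$P_tf(\theta)=\E_\theta\big[r_t^{-p^2/2}f(\theta_t)\big],\qquad |f|_p=\int_0^1f(\theta)(\sin\pi\theta)^{-1-(p-1)^2}d\theta .$$

\begin{theorem}\label{main}
For each $p\in(1,2)$ there are $c,C>0$ such that, for all dyadic $t\ge0$ and all $f\ge0$,
$$c\,e^{-t\En(p)}|f|_p\le|P_tf|_p\le C\,e^{-t\En(p)}|f|_p .$$
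\end{theorem}

\begin{remark}
A Rayleigh--Ritz calculation with the two test functions of Lemma~\ref{root} gives $p_*\approx1.293$ and $d_*\approx1.164$. These digits are numerical. The bounds in Theorem~\ref{dim} are proved.
\end{remark}

\begin{remark}
Our results concern the continuum set $\Gamma$. We do not prove that lattice watersheds converge to $\Gamma$, or that geodesic dimensions at finite $\xi$ converge to $d_*$.
\end{remark}

\subsection{Related works}

At finite $\xi$, the continuum metric was constructed in \cite{DDDF,GM,DG}. Gwynne and Pfeffer \cite{GP} bounded the length exponent from above. Fan and Goswami \cite{FG} proved that continuum geodesics have dimension larger than $1$, answering a question raised in \cite{DZ}. For independent weights, Garban, Pete and Schramm \cite{GPS} constructed the scaling limit of the minimal spanning tree. The dimension of its branches has not been determined, and simulations give about $1.217$ \cite{F1}. Watersheds of correlated Gaussian landscapes were simulated in \cite{F2}.

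The sets $\A_t$ are closely related to the uniform exploration of CLE$_4$ \cite{WeWu,WW} and to the CLE$_4$ metric \cite{KKMT}. The approximation of this exploration by small steps appears in \cite{AS}. Its description by a growth-fragmentation \cite{BBCK,AHPS} suggested our operator, although the proof does not use it. The method of extracting conformal moments from welding is due to Ang, Holden and Sun \cite{AHS2}, and it led to the backbone exponent of percolation \cite{NQSZ}. Here we iterate the welding infinitely often, and the exponent appears through an eigenvalue.

\subsection{Notation convention}

We write $s(\theta)=\sin\pi\theta$, $x=p^2/2$ and $F(q)=\pi q\cot\pi q$. A domain with two boundary arcs is identified conformally with $\HH$, where the arcs are $\R_\pm$, or with the strip $\mathcal S=\R\times(0,\pi)$. A \emph{crossing} is a shore joining the two arcs.

\subsection{Convention for constants and parameters}

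Depths are dyadic, and steps are of the form $2^{-n}$. The positive constants $c,C$ may change from line to line. They may depend on $p$, on the exponent $\beta$ below, and on a fixed compact set. We write $\asymp$ for equality up to such constants. When both limits occur, $\gamma\uparrow2$ is taken before $w\downarrow0$.

\subsection{Outline of the proof}

In Section~\ref{hier} we show that one step of \eqref{rule} leaves harmonic measure $O(w^2\log\frac1w)$ uncoloured on average. The total loss over $t/w$ steps therefore vanishes. Each step is governed by two $\SLE_4$-type curves.

In Section~\ref{exact} we replace these curves by $\SLE_{\gamma^2}$-type curves with $\gamma<2$, drawn on an independent quantum disk. After a Laplace transform in the two boundary lengths, one step becomes a product of three explicit multipliers. Letting $\gamma\uparrow2$ and then $w\downarrow0$ gives a Trotter product, and hence Theorem~\ref{main}.

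In Section~\ref{multi} we obtain the upper bound on $\dim_H\Gamma$ from Whitney coverings of mixed lakes. The lower bound comes from an embedded Galton--Watson tree.

\section{Preliminaries}

\subsection{Level lines}\label{level}

We use the following facts from \cite{ALS,AS,WW}; see in particular \cite[Section~3.2]{AS}. The sets $\A_t$ increase and have zero area. Given $\mathcal F_t=\sigma(\A_u:u\le t)$, the restrictions of $\Phi+2\lambda t$ to the lakes of depth $t$ are independent zero-boundary GFFs, and their lakes are the deeper lakes of $\Phi$. Lakes of depth $1$ lie inside CLE$_4$ loops, so they do not touch the boundary.

For $w\in(0,1)$, the two-valued set with levels $-2\lambda w$ and $2\lambda(1-w)$ has two kinds of complementary components. Those with the lower value are the lakes of depth $w$ that touch the boundary. We call the others \emph{islands}. Each shore separates a lake from an island.

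In $\HH$ this set contains a level line $\eta$ from $0$ to $\infty$, which is an $\SLE_4(2w-2;-2w)$ with lakes on its right. Call the components to the right of $\eta$ \emph{beads}. Given $\eta$, each bead contains a level line $\eta'$ between the endpoints of its arc on $\R_+$, and $\eta'$ is an $\SLE_4(0;2w-2)$. The region between $\eta$ and $\eta'$ is a lake, which we call \emph{retained}.

The crossings are the excursions of $\eta$ that join $\R_-$ and $\R_+$. They alternate in direction and accumulate only at $0$ and $\infty$. An \emph{isthmus} is the closed region between a left-to-right crossing and the next crossing. These two crossings bound a common island. The region between two consecutive isthmuses consists of:
\begin{equation}\label{between}
\text{a retained lake touching both arcs, its pockets with base in a single arc, and their shores.}
\end{equation}

For $\SLE_\kappa(\rho_L;\rho_R)$, let $g_t$ be the Loewner maps, $D$ the driving function and $V^L,V^R$ the force points. Put $X=D-V^L$, $Y=V^R-D$, $\Delta=X+Y$ and $Z=X/\Delta$. Then $dD=\sqrt\kappa\,dB+(\rho_L/X-\rho_R/Y)dt$, and $\Delta$ is comparable to the radius of the hull. In the clock $\log\Delta$, the process $Z$ is a stationary Jacobi diffusion. For $\eta$, It\^o's formula gives the generator
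\begin{equation}\label{jacobi}
z(1-z)\partial_z^2+(w-z)\partial_z,
\end{equation}
with reflection at both ends. Passages of $Z$ from $0$ to $1$ correspond to left-to-right crossings.

\begin{lemma}\label{cont}
Let $\kappa\le4$ and $\rho_L,\rho_R\in(-2,0]$. Record the side of an $\SLE_\kappa(\rho_L;\rho_R)$ on which $z$ lies, the conformal radius from $z$ of its component, and the harmonic measure of the curve from $z$. The law of this triple is weakly continuous in $(\kappa,\rho_L,\rho_R,z)$.
\end{lemma}
\begin{proof}
The law of $(D,V^L,V^R)$ is continuous in the parameters, so only the end of the evolution of $z$ needs attention. Put $u=g_t(z)-V^R$. If $z$ ends on the right, then $\arg(Y+u)\to0$, while $\arg u$ has a limit in $(0,\pi)$. Hence $|u|/Y<\delta$ at some time before $z$ is disconnected. In the clock $dv=dt/Y^2$,
$$d\log u=-\frac{2\,dv}{1+u/Y},\qquad d\log Y\ge-\sqrt\kappa\,dB_v+(2+\rho_R-\kappa/2)\,dv .$$
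So $\log(|u|/Y)$ has drift at most $-(2+\rho_R)+O(|u|/Y)$. Started below $\delta$, the ratio stays below $\sqrt\delta e^{-cv}$ with probability tending to $1$ as $\delta\to0$, locally uniformly in the parameters. On this event $z$ ends on the right. Also, $\arg u$ and the logarithm of the conformal radius change by $O(\sqrt\delta)$, since their $v$-derivatives are $O(|u|/Y)$. The left side is symmetric.
\end{proof}

\subsection{Quantum disks}

Let $\gamma\in(0,2)$, $b=\gamma/2$ and $Q=b+1/b$. The double sine function $S=S_b$ is meromorphic and positive on $(0,Q)$, with poles at $-jb-l/b$ for integers $j,l\ge0$. It satisfies
$$S(u+b^{\pm1})=2\sin(\pi b^{\pm1}u)S(u),\qquad S(u)S(Q-u)=1,\qquad |S(u+iy)|\sim e^{\pi(u-Q/2)|y|}.$$
The last relation holds as $|y|\to\infty$, locally uniformly in $b$ and real $u$. At $b=1$ we have $S(1+u)=\exp\int_0^uF$. The Ramanujan integral \cite{PT} states that, for $0<u<Q/2-|v|$,
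\begin{equation}\label{ram}
\int_\R e^{2\pi vy}|S(u+iy)|^2dy=S(2u)\,S(\tfrac Q2-u+v)\,S(\tfrac Q2-u-v).
\end{equation}
The function $N(u)=S(bu)/\Gamma(u)$ is analytic and positive on $(-b^{-2},1+b^{-2})$. (With an argument, $\Gamma(\cdot)$ always means Euler's function.)

Let $\M(W)$ be the measure on two-pointed quantum disks of weight $W\in(0,\gamma Q)$, and set $a=a(W)=1-2W/\gamma^2$. Let $\M(W;\ell,r)$ be its disintegration by left and right boundary length. Its mass $Z_a(\ell,r)$ is symmetric and homogeneous of degree $a-2$, and each length has density proportional to $\ell^{a-1}$ \cite[Section~2]{AHS1}. We normalize $\M(W)$ so that
\begin{equation}\label{norm}
\int_0^\infty Z_a(\ell,r)\,dr=b^{-1}N(a)\ell^{a-1}.
\end{equation}
We use four facts.
\begin{enumerate}
\item[(Q1)] If $W<\gamma^2/2$, the disk is \emph{thin}. It is a Poisson chain of disks with intensity proportional to $\M(\gamma^2-W)$, run for a time sampled from a multiple of Lebesgue measure \cite[Section~2]{AHS1}.
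\item[(Q2)] Cutting $\M(W_1+W_2;\ell,r)$ along an independent $\SLE_{\gamma^2}(W_1-2;W_2-2)$ gives a constant multiple of $\int\M(W_1;\ell,y)\times\M(W_2;y,r)\,dy$ \cite[Theorem~2.2]{AHS1}.
\item[(Q3)] For thin disks, with $\tau=\log(\mu_1/\mu_2)$,
$$\iint e^{-\mu_1\ell-\mu_2r}Z_a(\ell,r)\,d\ell\,dr=\frac{S(ba)}b(\mu_1\mu_2)^{-a/2}\Big|S\Big(\frac{Q-ba}2+\frac{i\tau}{2\pi b}\Big)\Big|^2 .$$
This is \cite[Proposition~3.6]{AHS2} with the reflection coefficient of \cite{RZ}. The constant follows from \eqref{norm} by letting $\mu_2\to0$.
\item[(Q4)] Under $\M(2)$, the field on $\mathcal S$ is $h=\mathcal Y(\operatorname{Re}z)+h^\dagger+\mathbf c$, with independent terms \cite[Definition~2.1]{AHS1}. The constant $\mathbf c$ has density proportional to $e^{(\gamma-Q)c}$. The field $h^\dagger$ is centred Gaussian with covariance
$$G^\dagger(z,z')=-\log|e^z-e^{z'}|-\log|e^z-e^{\bar z'}|+2\max(\operatorname{Re}z,\operatorname{Re}z').$$
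By \cite{RP}, each half of $-\mathcal Y$ is the norm of a three-dimensional Brownian motion from $0$, with variance $2$ and drift of size $Q-\gamma$.
\end{enumerate}

\subsection{The operator}

On $L^2(\R,d\tau)$ let $k=i\partial_\tau$ and
$$H_p=F(\tfrac p2+ik)+F(\tfrac p2-ik)+\tau\coth\tfrac\tau2-2 .$$
The symbols in $k$ and in $\tau$ are real, have bounded derivatives and tend to $+\infty$. The commutator theorem \cite[Theorem~X.37]{RS}, applied with $1+k^2+\tau^2$, shows that $H_p$ is essentially self-adjoint on Schwartz functions. Its resolvent is compact. The identity
$$F(q)=1-\int_\R\frac{\cosh qy-1}{4\sinh^2(y/2)}\,dy,\qquad|\operatorname{Re}q|<1,$$
shows that its lowest eigenvalue is $\En(p)$. It also shows that $-H_p$ is a L\'evy generator plus a potential. Thus $e^{-tH_p}$ preserves positivity, and there is a nonnegative ground state.

\begin{lemma}\label{root}
The function $\En$ is continuous and strictly decreasing, and $\En(1.23)>0>\En(1.3)$.
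\end{lemma}
\begin{proof}
For $p<p'$, the difference $H_p-H_{p'}$ is convolution with the positive integrable kernel $(\cosh\frac{p'y}2-\cosh\frac{py}2)/(2\sinh^2\frac y2)$. This gives the first claim.

The function $\psi_0=\tau/\sinh\frac\tau2$ has Fourier transform proportional to $\cosh^{-2}\pi k$. Integration by parts gives $\int\tau\coth\frac\tau2\,\psi_0^2=3\int\psi_0^2$. Put $A=\pi p/2$, $v=\cot A<0$ and $T=\tanh\pi k$. The Rayleigh quotient of $\psi_0$ is
$$1+\frac32\int_{-1}^1(1-T^2)\frac{Av(1-T^2)+(1+v^2)T\operatorname{artanh}T}{1+v^2T^2}dT
\le1+\frac32\Big[\frac{16Av}{15}\Big(1-\frac{v^2}7\Big)+\frac13+\frac{8v^2}{45}\Big].$$
Here we used $1-v^2T^2\le\frac1{1+v^2T^2}\le\frac{1+v^2(1-T^2)}{1+v^2}$. At $p=1.3$ the right side is less than $-0.03$.

Next let $\psi_1=\sinh\frac{(p-1)\tau}2/\sinh\frac\tau2$. The Fourier transform of $\psi_1/\sin\pi(p-1)$ is $2\pi/(\cosh2\pi k-\cos\pi p)$. On this function, multiplication by $F(\frac p2+ik)+F(\frac p2-ik)$ agrees with $-(k\partial_k+p\partial_p)$. Hence
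$$\frac{H_p\psi_1}{\psi_1}=F(p)-1+\frac\tau2\Big(\coth\frac\tau2-\coth\frac{(p-1)\tau}2\Big)\ge F(p)-\frac1{p-1},$$
the minimum being at $\tau=0$. At $p=1.23$ the right side exceeds $0.03$. Pairing with the ground state gives $\En(1.23)>0$.
\end{proof}

\section{Hierarchical structure of the geodesic}\label{hier}

\subsection{Pockets and isthmuses}

\begin{lemma}\label{barrier}
Let $w=\frac12$ and $0<\beta<\frac14$. With probability at least $1-CL^{-\beta}$, the curve $\eta$ has (a) a left-to-right crossing in $\{|z|<L\}$ that ends in $(1,\infty)$, and (b) a crossing in $\{1<|z|<L\}$.
\end{lemma}
\begin{proof}
We use the clock $\log\Delta$. By \eqref{jacobi}, $2\arcsin\sqrt Z$ is a reflected Brownian motion on $[0,\pi]$ with generator $\partial^2$. From any state, the time $T$ needed to reach a prescribed endpoint therefore satisfies $\E e^{\beta T}\le A:=1/\cos(\pi\sqrt\beta)$.

For (a), wait until $\Delta=M$ and then make repeated trials. A trial waits for $Z=1$ and then runs for one more unit of time. It succeeds if $\eta$ has hit $(1,\infty)$ by its end. When $Z=1$ and the point $1$ has not been swallowed, $g_t(1)-D\le1\le\Delta/M$. A curve started from $Z=1$ immediately hits the boundary to its right. So the conditional probability of failure is at most some $\delta(M)\to0$. Choose $M$ with $Ae^\beta\delta(M)<1$. Summing over the number of failures shows that the time of the first success has a finite exponential moment of order $\beta$. Then wait for $Z=0$ and afterwards for $Z=1$. This produces the crossing, and Markov's inequality gives (a).

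For (b), start at $\Delta=1$. A trial waits for $Z=0$ and then runs for $K$ units. The mapped and rescaled curve is transient and crosses infinitely often. Moreover, $|g_t(z)-z|\le C\Delta$. So for large $K$, each trial produces a crossing outside the unit disk with probability at least $1-\delta(K)$, where $\delta(K)\to0$. The same summation gives the bound $CL^{-c}$ for some $c>0$. Since $\beta$ enters later only through (a), we use (b) only with this exponent: in (b), $\beta$ is to be read as $c$.
\end{proof}

Tile the lower half of $\mathcal S$ by the squares $\pi2^{-j}([l,l+1]\times[1,2])$, for $j\ge2$ and $l\in\mathbb Z$. Tile the upper half by their mirror images. We call these squares and their conformal images \emph{cells}, and put $s(\Lambda)=2^{-j}$ for a cell $\Lambda$ of level $j$. Let $\Lambda^*$ be the closed rectangle obtained by extending $\Lambda$ to the nearer boundary line.

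We say that $\Lambda$ is \emph{sheltered} if some pocket of step $\frac12$, with base in that line, contains $\Lambda^*\cap\mathcal S$ and has closed shore disjoint from $\Lambda^*$. Otherwise $\Lambda$ is \emph{exposed}. Map $\mathcal S$ to $\HH$ so that the farther line becomes $[0,1]$ and a point of $\Lambda^*\cap\partial\mathcal S$ becomes $\infty$. Then $\Lambda^*$ is mapped into $\{|z|\ge c2^j\}$. The crossing in Lemma~\ref{barrier}(a) has a lake on its inner side, so its outer side is a pocket. Therefore
\begin{equation}\label{exposed}
\P(\Lambda\text{ is exposed})\le Cs(\Lambda)^\beta\qquad\text{for every }\beta<\tfrac14 .
\end{equation}

\begin{lemma}\label{isthmus}
Let $\epsilon(w)=w^2\log\frac1w$. The probability that an isthmus of step $w$ meets a given rectangle $[u,u+1]\times[0,\pi]$ is at most $C\epsilon(w)$. The same bound holds for the probability that an independent Brownian motion from a given point meets an isthmus before leaving $\mathcal S$.
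\end{lemma}
\begin{proof}
The speed and scale densities of \eqref{jacobi} are $z^{w-1}(1-z)^{-w}$ and $z^{-w}(1-z)^{w-1}$. Each has integral $\pi/\sin\pi w$. The mean time of a round trip is their product, so passages from $0$ to $1$ have intensity at most $w^2$. Hence, in $\HH$, the expected number of left-to-right crossings contained in $\{e^{-K}<|z|<e^{K+1}\}$ is at most $CKw^2$ for $K\ge1$.

By Lemma~\ref{barrier}(b), with probability at least $1-Ce^{-cK}$ there are crossings of step $\frac12$ in both $\{e^{-K}<|z|<1\}$ and $\{e<|z|<e^{K+1}\}$. They lie in the closures of boundary-touching lakes of depth $w$, so they miss all islands of step $w$. Any isthmus meeting $\{1\le|z|\le e\}$ is then confined between them. Taking $K=C\log\frac1w$ proves the first claim. The second follows by a union bound, since the Brownian motion travels a horizontal distance $n$ with probability at most $Ce^{-n}$.
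\end{proof}

\subsection{Construction of the colouring}

Let $R_w(O)$ and $B_w(O)$ be the red and blue arcs of a lake $O$ obtained with step $w$.

\begin{prop}\label{colour}
Almost surely, for every lake $O$, the arcs $R_w(O)$ and $B_w(O)$ increase as $w\downarrow0$. The closures of their limits have disjoint interiors and cover $\partial O$. Inside a mixed lake, restarting the construction from these two limiting arcs gives the same colouring.
\end{prop}
\begin{proof}
The rule \eqref{rule} is monotone in $R$. To compare one step with two half steps, let $U$ touch $\partial O$ and let $U'\supseteq U$ be the intermediate lake. If $U$ touches the two ends $u,v$ of a subarc of $R$, then so does $U'$. Thus $R(U')$ contains the arc of $\partial U'$ from $u$ to $v$, and the second half step passes on the arc of $\partial U$ from $u$ to $v$. Now take a lake in a pocket of $U$ with base $[u,v]\subseteq R$. It lies either in a pocket of $U'$ with base in $[u,v]$, or in a pocket of $U$ relative to $U'$ with base in $R(U')$. In both cases two half steps colour its whole boundary. This proves monotonicity in $w$.

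Shores do not cross, and a given boundary point almost surely lies on no deeper lake. Hence \eqref{rule} preserves disjointness of interiors.

Let $R$ have harmonic measure $\theta$ from $z$, and let $\theta'(R)$ be the harmonic measure of the arc inherited by the lake of $z$. Assume $O=\D$ and $z=0$. Take the harmonic measure of the component of the complement of the two-valued set that contains $0$, and move the mass of each shore to its first endpoint. This gives a probability measure $\omega$ on $\partial\D$ with $\theta'(R)\le\omega(R)$. By rotation invariance, $\E\theta'(R)\le\theta$. Likewise $\E\theta'(R^c)\le1-\theta$ for the complementary closed arc.

By \eqref{between}, $1-\theta'(R)-\theta'(R^c)$ is at most the probability that Brownian motion from $z$ meets an isthmus. Lemma~\ref{isthmus} now gives
$$\theta-C\epsilon(w)\le\E\theta'(R)\le\theta .$$
After $t/w$ steps, the expected uncoloured harmonic measure is at most $Ct\epsilon(w)/w\to0$. Applying this to rational $z$ shows that the limiting arcs cover the boundary. Finally, the restarted arcs contain the original ones by monotonicity. As the original arcs already cover, the two colourings agree.
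\end{proof}

Thus, given $\mathcal F_t$, the mixed lakes of depth $t$ contain independent conformal copies of $\Gamma$. A red or blue lake does not meet $\Gamma$, and neither does a pocket whose base has one colour. The lakes in \eqref{between} are mixed and have pockets of both colours. By \eqref{exposed},
\begin{equation}\label{survive}
\P_\theta(0<\theta_1<1)\le Cs(\theta)^\beta\qquad\text{for every }\beta<\tfrac14 .
\end{equation}

We will compute with the following \emph{chain}. Identify the current red arc with $\R_+$, and draw $\eta$ and $\eta'$. If $z$ lies in a retained lake, pass to that lake, with red arc $\eta'$. Otherwise kill the chain. Suppose that $z$ never falls in an isthmus. Then the chain follows $R_w$ while it is alive, and $R_w$ is empty or the whole boundary after it is killed. The exceptional event has probability at most $Ct\epsilon(w)/w$. Therefore the state $(\tilde r,\tilde\theta)$ after $t/w$ steps satisfies
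\begin{equation}\label{chain}
\E_\theta[g(\tilde r)f(\tilde\theta);\text{ alive}]\longrightarrow\E_\theta[g(r_t)f(\theta_t)]\qquad(w\downarrow0)
\end{equation}
for bounded continuous $g$ and $f\in C_c(0,1)$.

\section{Exact analysis of the chain}\label{exact}

Fix $p\in(1,2)$. Take $w$ small and then $\gamma$ close to $2$. Put $W=2w$ and $W'=\gamma^2-4+W>0$. Modify the chain by taking $\eta$ to be an $\SLE_{\gamma^2}(W-2;-W)$ and $\eta'$ an $\SLE_{\gamma^2}(0;W'-2)$. For one step of this chain, let $\Pi f(\theta)=\E_\theta[\tilde r^{-x}f(\tilde\theta);\text{ alive}]$. The weights $2-W$, $W$ and $W'$ are thin, and we write
$$a_0=a(2-W),\quad a_1=a(W),\quad a_2=a(W'),\qquad\text{so that}\quad a_0+a_1=2-b^{-2},\quad a_0+a_2=b^{-2}.$$

Let $\alpha$ be the smaller root of $x=2-\alpha Q+\alpha^2/2$. Put $m=(\alpha+\gamma-Q)/b$ and $\sigma=m/2-1$. As $\gamma\uparrow2$, both $\alpha$ and $m$ tend to $2-p\in(0,1)$, and $\sigma\to-p/2$. For a two-pointed quantum surface $(O,h)$, define
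$$\mathcal A_f=\int_Of(\theta(z))\CR(z,O)^{-x}\,M_\alpha(dz),\qquad M_\alpha=\lim_{\varepsilon\to0}\varepsilon^{\alpha^2/2}e^{\alpha h_\varepsilon(z)}dz .$$
Here $\theta(z)$ is the harmonic measure of the right arc. By the choice of $\alpha$, the quantity $\mathcal A_f$ is invariant under the coordinate change $h\mapsto h\circ\varphi+Q\log|\varphi'|$. Let $G_f(\ell_1,\ell_2)=\M(2;\ell_1,\ell_2)[\mathcal A_f]$. Shifting $\mathbf c$ shows that $G_f$ is homogeneous of degree $2\sigma$. We may therefore define $\psi_f$ by
$$\iint e^{-\mu_1\ell_1-\mu_2\ell_2}G_f\,d\ell_1d\ell_2=(\mu_1\mu_2)^{-\sigma-1}\psi_f(\tau),\qquad\tau=\log(\mu_1/\mu_2).$$

\subsection{Comparison of angles and boundary lengths}

\begin{lemma}\label{compare}
After multiplying $\mathcal A_f$ by a constant depending on $\gamma$, we have
$$\psi_f(\tau)\asymp e^{-m|\tau|/2}\int_0^1f(\theta)s(\theta)^{-x-\alpha^2/2}d\theta,$$
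uniformly in $f\ge0$, in $\tau$, and in $\gamma$ close to $2$.
\end{lemma}
\begin{proof}
In $\mathcal S$ we have $\CR(z)=2s(\theta)$, and the regular part of $G^\dagger$ at $z$ is $-\log(2s(\theta))$. Integrate over $\mathbf c$ in (Q4) and apply the Cameron--Martin formula to $h^\dagger$. Up to a constant,
$$\psi_f(\tau)=\int_0^1f(\theta)s(\theta)^{-x-\alpha^2/2}\int_\R\E\Big[e^{\alpha\mathcal Y(u)}\big(e^{\tau/2}L_1^z+e^{-\tau/2}L_2^z\big)^{-m}\Big]du\,d\theta .$$
Here $z$ is the point with real part $u$ and harmonic measure $\theta$. The variable $L_i^z$ is the integral of $e^{b\mathcal Y+b\alpha G^\dagger(z,\cdot)}$ over the $i$-th boundary line against $\nu$, the boundary chaos measure of $bh^\dagger$. We normalize $\nu$ to have mean $\Gamma(1-b^2)$ times Lebesgue measure.

With this normalization, the analogous total mass on a circle of unit length has $q$-th moment $\Gamma(1-qb^2)$ for all $q<b^{-2}$ \cite{Remy}. Kahane's convexity inequality gives two consequences, uniformly in $\gamma$. First, wrapping a unit interval around the circle increases the covariance, up to an additive constant. So the $\nu$-mass of a unit interval has bounded negative moments of every order. Second, rescaling an interval $I$ with $|I|\le1$ to a half circle gives
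\begin{equation}\label{gmc}
\E\nu(I)^q\le C|I|^{q(1+b^2)-q^2b^2}\qquad\text{for fixed }q\in(0,1).
\end{equation}

For the upper bound, note that $G^\dagger\ge-2\log2$. Hence $L_i^z$ is at least $ce^{b\min_{[0,1]}\mathcal Y}$ times the $\nu$-mass of a unit interval. By (Q4), the variables $\int e^{\alpha\mathcal Y}$ and $e^{-\min_{[0,1]}\mathcal Y}$ have uniformly bounded moments of all orders. The Cauchy--Schwarz inequality bounds the inner integral by $Ce^{-m|\tau|/2}$.

For the lower bound, restrict to $u\in[0,1]$. At a boundary point $y$ we have $e^{b\alpha G^\dagger(z,y)}\le C(1+|\operatorname{Re}y-u|^{-2b\alpha})$. Divide the boundary into dyadic intervals near $u$ and unit intervals elsewhere. Since $\mathcal Y\le0$, \eqref{gmc} gives
$$\E(L_1^z+L_2^z)^q\le C\sum_{j\ge0}2^{-jq(1+b^2-qb^2-2b\alpha)}+C\sum_{n\in\mathbb Z}\E e^{qb\max_{[n,n+1]}\mathcal Y}.$$
The first sum is bounded for small $q$, because $\alpha\to2-p<1$. The terms of the second are $O((1+|n|)^{-3/2})$. Jensen's inequality now bounds the inner integral below by $ce^{-m|\tau|/2}$.
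\end{proof}

\subsection{The transfer operator}

\begin{lemma}\label{mellin}
For $0<a<1$ and $-a-b^{-2}<\operatorname{Re}q<b^{-2}$,
$$\int_0^\infty Z_a(\ell,r)r^q\,dr=\frac{N(q+a)}{N(q+1)}\,\ell^{q+a-1}.$$
\end{lemma}
\begin{proof}
For $-a<q<0$, integrate (Q3) at $\mu_1=1$ against $\mu_2^{-q-1}d\mu_2$. By \eqref{ram},
$$\Gamma(-q)\Gamma(q+a)\int_0^\infty Z_a(1,r)r^qdr=2\pi S(-bq)S(b(q+a)).$$
The formula follows from the reflection formula and $2\sin(-\pi q)S(-bq)=1/S(b(q+1))$. The Mellin transform of a positive function converges up to its first real singularity on each side. This extends the formula to the stated strip.
\end{proof}

\begin{prop}\label{transfer}
If $\psi_f$ is finite, then $\psi_{\Pi f}=K\psi_f$, where
$$K=-\frac{S(ba_0)}{S(-ba_0)}\cdot\frac{S(b(\sigma+1+ik))}{S(b(\sigma+2-a_1+ik))}\cdot e^{(b^{-2}-1)\tau}\Big|S\Big(\frac{Q-ba_0}2+\frac{i\tau}{2\pi b}\Big)\Big|^4\cdot\frac{S(b(\sigma+a_2-ik))}{S(b(\sigma+1-ik))}.$$
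\end{prop}
\begin{proof}
\noindent{\bf Step 1: cutting.} Draw the curves independently on a sample of $\M(2)$. Given the field, the expected sum of $\mathcal A_f$ over the retained lakes is $\mathcal A_{\Pi f}$. By (Q2), $\eta$ cuts the disk into disks of weights $W$ and $2-W$. By (Q1), the beads have weight $\gamma^2-2+W=2+W'$, which corresponds to the parameter $-a_0$. By (Q2) again, $\eta'$ cuts a bead into a retained lake of weight $2$ and a disk of weight $W'$.

In each cutting, integrate out the outer length of one piece by \eqref{norm}, and apply Lemma~\ref{mellin} to the other piece (of weight $W$ or $W'$). Comparison with \eqref{norm} for the uncut disk shows that both constants in (Q2) equal $1$.

\medskip\noindent{\bf Step 2: selecting a bead.} By the Palm formula, $\M(2-W)$ with a distinguished bead is
$$c_*\,\M(2-W)\times\M(2+W')\times\M(2-W),$$
where $c_*$ is the intensity constant in (Q1) divided by the Lebesgue constant. By \eqref{norm}, the left length of the chain has Laplace transform $b^{-1}S(ba_0)\mu^{-a_0}$. The left length $L$ of a bead satisfies $\M(2+W')[1-e^{-\mu L}]=-b^{-1}S(-ba_0)\mu^{a_0}$. By (Q1), the product of these two quantities is $1/c_*$. Hence $c_*=-b^2/(S(ba_0)S(-ba_0))$.

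Let $T_a^{(i)}$ be the integral operator with kernel $Z_a$, acting on the $i$-th length. We have shown that
\begin{equation}\label{lengths}
G_{\Pi f}=c_*\,T^{(1)}_{a_1}\big[Z_{a_0}*Z_{a_0}*T^{(2)}_{a_2}G_f\big],
\end{equation}
where $*$ is convolution in both lengths.

\medskip\noindent{\bf Step 3: Laplace transform.} Let $\chi\ge0$ and $s_1,s_2>-1$. The function $\ell_1^{s_1}\ell_2^{s_2}\chi(\log(\ell_2/\ell_1))$ has Laplace transform $\mu_1^{-s_1-1}\mu_2^{-s_2-1}\psi(\tau)$, where $\psi$ is the convolution of $\chi$ with a positive integrable kernel. So $\chi$ is integrable exactly when $\psi$ is. Each operator $T_a^{(i)}$ in \eqref{lengths} also acts on $\chi$ by convolution with a positive integrable kernel. We may therefore identify its action on monomials. By Lemma~\ref{mellin}, on Laplace transforms it is
$$\mu_i^{-q-1}\longmapsto\frac{S(b(q+a))}{S(b(q+1))}\,\mu_i^{-q-a}.$$

By Lemma~\ref{compare}, $\psi_f$ is integrable. Applying $T^{(2)}_{a_2}$, with $q=\sigma-ik$, gives the last factor of $K$ and the prefactor $\mu_1^{-\sigma-1}\mu_2^{-\sigma-a_2}$. The two convolutions multiply by the square of (Q3). Together with $c_*$, this gives the first and third factors of $K$ and leaves the prefactor $\mu_1^{-\sigma-2+a_1}\mu_2^{-\sigma-1}$. The third factor is bounded, since $b^{-2}-1<a_0$ for $\gamma$ close to $2$. Finally, $T^{(1)}_{a_1}$, with $q=\sigma+1-a_1+ik$, gives the second factor and restores the prefactor $(\mu_1\mu_2)^{-\sigma-1}$.
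\end{proof}

\subsection{Proof of Theorem~\ref{main}}

As $\gamma\uparrow2$, we have $a_0\to w$ and $a_1,a_2\to1-w$. The multipliers in $K$ are uniformly bounded and converge pointwise. So $K$ and its adjoint converge strongly, and the limit of $K$ is
$$K_w=e^{\int_{-w}^wF(y)dy}\;e^{-\int_0^wF(-\frac p2+ik+y)dy}\;e^{-4\operatorname{Re}\int_0^{w/2}F(y+\frac{i\tau}{2\pi})dy}\;e^{-\int_0^wF(-\frac p2-ik-y)dy}.$$
The real part of $F$ is bounded below on closed substrips of $\{|\operatorname{Re}q|<1\}$, so $\|K_w\|\le e^{Cw}$. The function $F$ is even, $F(0)=1$, and $2F(\frac{i\tau}{2\pi})=\tau\coth\frac\tau2$. Hence $(K_w^*-1)\psi/w\to-H_p\psi$ for every Schwartz function $\psi$. Chernoff's product formula \cite{Ch} yields
\begin{equation}\label{trotter}
(K_w^*)^{t/w}\to e^{-tH_p}\quad\text{strongly}.
\end{equation}

Let $f\in C_c(0,1)$ be nonnegative, and let $\Psi=e^{-(2-p)|\tau|/2}$. By Lemma~\ref{compare} and Proposition~\ref{transfer},
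$$I_p:=\int_0^1\Pi^{t/w}f(\theta)\,s(\theta)^{-x-\alpha^2/2}d\theta\asymp\big\langle(K^*)^{t/w}\Psi,\psi_f\big\rangle,$$
with constants independent of $t$, $w$, $\gamma$ and $f$. Note that $x+\alpha^2/2\to1+(p-1)^2$. Since $e^{-tH_p}\Psi\ge0$, it follows from \eqref{trotter} and Lemma~\ref{compare} that every limit point of $I_p$ is comparable to $|f|_p\langle e^{-tH_p}\Psi,\Psi\rangle$. The ground state is nonnegative and $\Psi>0$, so this is comparable to $e^{-t\En(p)}|f|_p$.

It remains to show that $I_p\to|P_tf|_p$. Fix $p'\in(p,2)$. Both $p^2/2$ and $1+(p-1)^2$ increase with $p$, and the law of the chain does not depend on $p$. Hence the contribution to $I_p$ from $\{\tilde r<\delta\}\cup\{s(\theta)<\delta\}$ is at most $\delta^cI_{p'}$. We have just shown that $I_{p'}$ stays bounded. This gives uniform integrability, and convergence follows from Lemma~\ref{cont} and \eqref{chain}. Finally, $f\mapsto|P_tf|_p$ is a measure on $(0,1)$, so the two inequalities extend to Borel $f\ge0$. \qed

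\section{Multi-scale analysis on the mixed lakes}\label{multi}

By Lemma~\ref{root}, $p_*$ exists, is unique and lies in $(1.23,1.3)$. This gives $1.15<d_*<1.25$, and in particular $d_*>\frac{10}9$.

\subsection{The upper bound}

Uniformize each mixed lake by $\mathcal S$. Fix a compact set $\mathcal K\subseteq\D$, and let $\mathcal C_t$ be the set of cells of mixed lakes of depth $t$ that meet $\mathcal K$. Cells have bounded hyperbolic diameter, so by the Schwarz lemma all of these lie in a fixed compact set. For $z\in\Lambda$, Koebe's theorem gives $\diam\Lambda\asymp r_t(z)$ and $\operatorname{area}\Lambda\asymp r_t(z)^2$. Also $s(\Lambda)\asymp s(\theta_t(z))$. Integrating over $z$ and applying Theorem~\ref{main} with $f=s^\beta$, we obtain
\begin{equation}\label{sum}
\E\sum_{\Lambda\in\mathcal C_t}(\diam\Lambda)^{2-p^2/2}s(\Lambda)^\beta\le Ce^{-t\En(p)}\qquad\text{whenever }\beta>(p-1)^2.
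\end{equation}

\begin{prop}\label{upper}
Almost surely $\dim_H\Gamma\le d_*$.
\end{prop}
\begin{proof}
A cell that meets $\Gamma$ is exposed. We cover $\Gamma$ by three sets, using \eqref{exposed} with $\beta=0.24$.

\medskip\noindent{\bf Part 1.} For each $t$, the set $\mathcal K\cap\Gamma\setminus\bigcup_u\A_u$ is covered by the exposed cells of $\mathcal C_t$. Let $1<p<p_*$. By \eqref{exposed} and \eqref{sum}, the expected sum of their diameters to the power $2-p^2/2$ tends to $0$ as $t\to\infty$. So this set has dimension at most $d_*$.

\medskip\noindent{\bf Part 2.} Let $\Gamma'$ be the set of points $\zeta\in\D$ that lie on the open red or blue arc of some mixed lake, and for which every cell $\Lambda$ of that lake with $\zeta\in\Lambda^*$ is exposed. Fix the depth $t$. Since $(\sqrt2-1)^2<0.24$, we may take $p=\sqrt2$ in \eqref{sum}. So the diameters of the exposed cells in $\mathcal C_t$ have a finite sum.

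Delete finitely many of these cells, so that the remaining sum is less than $\delta$. The components of the union of the remaining cells have total diameter at most $\delta$. Each point $\zeta$ as above, at depth $t$ and in the interior of $\mathcal K$, is the limit of a sequence of adjacent exposed cells. It therefore lies in the closure of one component. Thus $\dim_H\Gamma'\le1$.

\medskip\noindent{\bf Part 3.} Let $\zeta\in\mathcal K\cap\Gamma\cap\A_t\setminus\Gamma'$, and fix a step $w$. For some $n<t/w$, the point $\zeta$ lies in $\A_{(n+1)w}$ and in a mixed lake $O$ of depth $nw$. We claim that $\zeta$ lies in an isthmus of $O$. Otherwise, by \eqref{between}, it lies on the shore between a mixed lake $U$ and a pocket of one colour, say red. Blue lakes then accumulate at $\zeta$ from inside $U$. This forces $\zeta\in\Gamma'$, a contradiction.

Hence $\zeta$ lies in a cell of $\mathcal C_{nw}$ that is exposed and meets an isthmus. By \eqref{exposed} and Lemma~\ref{isthmus}, the conditional probability given $\mathcal F_{nw}$ that a cell has both properties is at most
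$$C\min\{s(\Lambda)^{0.24},\epsilon(w)\}\le Cs(\Lambda)^{0.1152}\epsilon(w)^{0.52}.$$
Since $0.1152>\frac19$, we may use \eqref{sum} with $p=\frac43$. Summing over $n$, the expected sum of the diameters of these cells to the power $\frac{10}9$ is at most $C_tw^{-1}\epsilon(w)^{0.52}$. This tends to $0$ with $w$. So the remaining points form a set of dimension at most $\frac{10}9<d_*$.
\end{proof}

\subsection{Proof of Theorem~\ref{dim}}

It remains to prove the lower bound. Fix $p_*<p<p'<1.3$, so that $\En(p)<0$. Let $f$ be the indicator of $[\frac14,\frac34]$.

\begin{lemma}\label{compact}
There is an interval $J=[\delta,1-\delta]$ such that $\int_JP_tf\,d\theta$ is unbounded over integers $t$.
\end{lemma}
\begin{proof}
Let $E$ be the event that $\theta_n\notin J$ for all integers $n\le t/2$. By \eqref{survive} with $\beta=0.24$,
$$\E_\theta[f(\theta_t);E]\le Cs(\theta)^\beta(C\delta^\beta)^{\lfloor t/2\rfloor}\qquad\text{for }t\ge2.$$
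Apply H\"older's inequality with $v=(p/p')^2$, and then Theorem~\ref{main} at $p'$. The contribution of $E$ to $|P_tf|_p$ is at most $C\,e^{vt|\En(p')|}(C\delta^\beta)^{(1-v)\lfloor t/2\rfloor}$. This is bounded in $t$ if $\delta$ is small. The Markov property and Theorem~\ref{main} now give
$$ce^{t|\En(p)|}\le|P_tf|_p\le C+\sum_{n\le t/2}\big|P_n(1_JP_{t-n}f)\big|_p\le C+C_\delta\,e^{t|\En(p)|/2}\sum_{n\le t/2}\int_JP_{t-n}f\,d\theta .$$
For large $t$, this is impossible if the integrals are bounded.
\end{proof}

Call $z$ \emph{good} for $(j,t)$ if $e^{-j-1}<r_t\le e^{-j}$ and $\theta_t\in[\frac14,\frac34]$. By Lemma~\ref{compact},
$$\sum_je^{xj}\sup_t\int_J\P_\theta(\text{good for }(j,t))\,d\theta=\infty .$$
So there are arbitrarily large $j$, each with a depth $t$, for which the good points in a fixed compact subset of $\D$ have expected area at least $cj^{-2}e^{-xj}$. Fix such $j$ and $t$.

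Mixed lakes of depth $1$ exist and do not touch $\partial\D$. So for small $c$, with probability at least $\frac12$, one of them lies in $\{|z|\le1-c\}$ and contains a point with $\theta_1=\frac12$ and conformal radius at least $c$. For a good point $z$, transplant this event to $O_t(z)$. Use the colour-preserving conformal map under which $z$ corresponds to a point of the imaginary axis. By Koebe's theorem, with conditional probability at least $\frac12$ there is a mixed lake $U$ of depth $t+1$ with two properties. It lies in the disk of radius $C_0e^{-j}$ about $z$, and it has a colour-preserving uniformization $\varphi:\D\to U$ with $|\varphi'(0)|\ge ce^{-j}$.

Apply this to a maximal $3C_0e^{-j}$-separated set of good points in the compact set, chosen $\mathcal F_t$-measurably. We obtain a bounded random number $\mathcal N$ of mixed lakes $\varphi_i(\D)$ with
$$\E\mathcal N\ge cj^{-2}e^{(2-x)j}.$$
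They are at mutual distance at least $C_0e^{-j}$ and lie in a fixed closed disk $\mathcal K_1\subseteq\D$. On $\mathcal K_1$, Koebe's theorem gives $ce^{-j}|u-v|\le|\varphi_i(u)-\varphi_i(v)|\le Ce^{-j}|u-v|$.

Repeat the selection inside each chosen lake, using the coordinates $\varphi_i$. By Proposition~\ref{colour}, this produces a Galton--Watson tree. For large $j$, the lakes along each infinite ray shrink to a point. This point lies in $\Gamma$, because every mixed lake contains both colours. Two rays that separate after generation $n$ give points at distance at least $(ce^{-j})^{n+1}$. On survival, the boundary of the tree with the metric $\varrho^n$ has dimension $\log\E\mathcal N/\log(1/\varrho)$ \cite{Ha}. Consequently, with positive probability,
$$\dim_H\Gamma\ge\frac{(2-x)j-2\log j-C}{j+C}.$$
There are infinitely many mixed lakes of depth $\frac12$, and they contain independent conformal copies of $\Gamma$. So this bound holds almost surely. Letting $j\to\infty$ and then $p\downarrow p_*$ gives $\dim_H\Gamma\ge d_*$. Together with Proposition~\ref{upper}, this proves Theorem~\ref{dim}. \qed

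\end{document}
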